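\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem*{theoremC}{Theorem~C}
\newtheorem*{corollaryD}{Corollary~D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\ov}{\overline}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\avol}{\widehat{vol}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}

\title{On the positivity of the arithmetic volumes of correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}
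\subjclass{Primary 14G40; Secondary 11G50, 37P30}

\begin{document}

\begin{abstract}
We prove a Bogomolov-type theorem for arbitrary nef heights. If a correspondence between two projectively embedded varieties is not a fiber product up to finite covers, then its arithmetic volume is bounded below in terms of its dimension and degree alone, whatever the metrics. We also characterize fiber products and semiabelian group laws by their small points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a projective variety of dimension $n$ over $\Qb$, and let $\ov N$ be a nef adelic line bundle on $V$ with $N$ big (see \S\ref{sec:prelim} for conventions). Its arithmetic volume is $\avol(\ov N)=\ov N^{n+1}$. By a theorem of Zhang, $\avol(\ov N)/N^n$ agrees up to a factor $n+1$ with the essential minimum
\[
 \zeta(V,\ov N):=\inf\{\ep\in\RR\mid\text{the points with $h_{\ov N}\le\ep$ are Zariski dense in $V$}\}.
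\]
Yuan \cite{Y09} proved the Brunn--Minkowski inequality for arithmetic volumes, and Ikoma \cite{I} found its equality cases on the nef and big cone. Weil heights, N\'eron--Tate heights and dynamical heights have volume zero, and so lie on the boundary of that cone. There the question of strict concavity asks when a sum of bundles of volume zero has positive volume, and it contains the Bogomolov conjecture.

The Bogomolov conjecture was proved for tori by Zhang \cite{Z95a}, for abelian varieties by Ullmo \cite{U} and Zhang \cite{Z98}, and for semiabelian varieties by David--Philippon \cite{DP} (see also K\"uhne \cite{K}). Uniform versions are due to Gao--Ge--K\"uhne \cite{GGK} and Lin--Lu--Yap \cite{LLY}, and a version for split dynamical systems to Ghioca--Nguyen--Ye \cite{GNY}. These results rely on a group law or on an endomorphism. We show that there is a height gap which needs neither, and whose size does not depend on the metric.

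Let $V\subset X\times Z$ be a subvariety. Inside an algebraic closure of $\Qb(V)$, let $F_X$ and $F_Z$ be the algebraic closures of the function fields of the two images of $V$. Borrowing a term from model theory, we call $V$ \emph{modular} if
\[
 \dim V=\operatorname{trdeg}F_X+\operatorname{trdeg}F_Z-\operatorname{trdeg}(F_X\cap F_Z).
\]
This means that, up to generically finite covers, $V$ is a component of the fiber product of its images over a common quotient. The incidence variety of points and lines in $\PP^2$ is not modular. If $Y$ is a subvariety of a commutative algebraic group, then $\{(x,z)\mid x-z\in Y\}$ is modular exactly when $Y$ is a coset.

\begin{theoremA}[Theorem~\ref{thm:A}]
For every $n$ there is an effectively computable $\kappa(n)$ with the following property. Let $\ov L$ and $\ov M$ be nef adelic line bundles on $X$ and $Z$, with $L$ and $M$ very ample. If $V\subset X\times Z$ has dimension $n$ and degree $D$, and is not modular, then
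\[
 \frac{\avol\bigl((\ov L\boxplus\ov M)|_V\bigr)}{D}\ \ge\ \zeta(V,\ov L\boxplus\ov M)\ \ge\ (2D)^{-\kappa(n)}.
\]
\end{theoremA}

The bound involves neither the metrics nor a field of definition. Its qualitative content holds for many heights that are not nef. Fix a very ample line bundle $H$ on $X$. We call a generic sequence $(x_\nu)$ in $X(\Qb)$ \emph{rigid} if, for every $r$, some birational model of $X$ carries a nef $\ov N$ such that $N-rH$ is big and $\limsup h_{\ov N}(x_\nu)\le 1$. Small generic sequences are rigid whenever the equidistribution theorem of Balla\"y--Sombra \cite{BS} applies (Lemma~\ref{lem:BS}). That theorem includes those of Yuan \cite{Y08} and K\"uhne \cite{K}.

If $V\subset\prod X_i$ dominates each factor, a \emph{cover} of $V$ is a subvariety $V'\subset\prod X_i'$ mapping onto $V$, where each $X_i'\to X_i$ is surjective and generically finite.

\begin{theoremB}[Theorem~\ref{thm:B}]
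Let $V\subset X\times Z$ dominate both factors. The following are equivalent.
\begin{enumerate}
\item $V$ is modular.
\item Some cover of $V$ carries a generic sequence whose two projections are rigid.
\end{enumerate}
In particular, let $\ov D$ on $X$ and $\ov E$ on $Z$ satisfy the condition of Balla\"y--Sombra. If $V$ is not modular, then $\zeta(V,\ov D\boxplus\ov E)>\zeta(X,\ov D)+\zeta(Z,\ov E)$.
\end{theoremB}

Applied to $\{x-z\in Y\}$, Theorem~B gives the Bogomolov conjecture for semiabelian varieties. The next theorem goes in the opposite direction: it constructs a semiabelian variety out of small points.

\begin{theoremC}[Theorem~\ref{thm:C}]
Let $X_1,X_2,X_3$ have dimension $d\ge1$, and let $V\subset X_1\times X_2\times X_3$ have dimension $2d$ and dominate each product of two factors. The following are equivalent.
\begin{enumerate}
\item Some cover of $V$ carries a generic sequence whose three projections are rigid.
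\item There are a semiabelian variety $G$ of dimension $d$, a cover $V'\subset\prod X_i'$, and dominant rational maps $g_i:X_i'\dashrightarrow G$ with $g_1+g_2+g_3=0$ on $V'$.
\end{enumerate}
\end{theoremC}

This is an analogue for heights of the theorem of Elekes--Szab\'o \cite{ES}. The passage from modularity to a commutative group follows Hrushovski's method, as in Bays--Breuillard \cite{BBr}.

For hypersurfaces, the constant that we obtain is explicit. Put
\begin{equation}\label{eq:c}
 c(n,\delta):=\frac{1}{256\,n\delta\,\ell^2(\ell-1)^2},\qquad \ell:=\binom{n+\delta}{n}.
\end{equation}

\begin{corollaryD}[Corollary~\ref{cor:D}]
Let $\ov L$ be a nef adelic line bundle on an $n$-dimensional variety, with $L$ very ample, and let $\ep<c(n,\delta)$. The prime divisors $Y$ of degree at most $\delta$ with $\zeta(Y,\ov L)\le\ep$ lie in a closed subset of dimension at most one of the Chow variety.
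\end{corollaryD}

For example, for every nef metric on $\mathcal O(1)$, a general line in $\PP^2$ has essential minimum greater than $1/20000$. The same estimate gives a short proof of a uniform lower bound for essential minima in abelian varieties, polynomial in the degree (Corollary~\ref{cor:abelian}). We do not obtain the additional factor given by the Faltings height in \cite{GGK}, and our exponents are far from optimal.

Here is the plan. In \S\ref{sec:prelim} we recall the results that we use and study rigid sequences. In \S\ref{sec:var} we prove a variational inequality whose error term is independent of the metric (Proposition~\ref{prop:var}). In \S\ref{sec:gap} we apply it to a test function adapted to the metric, and obtain the basic gap (Theorem~\ref{thm:gap}). In \S\ref{sec:fib} we show that smallness passes to fibers and fiber products. Theorems~A and~B are proved in \S\ref{sec:mod}, and Theorem~C in \S\ref{sec:group}.

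\section{Essential minima and rigid sequences}\label{sec:prelim}

A \emph{variety} is an integral projective scheme over $\Qb$. A sequence of algebraic points is \emph{generic} if each proper closed subset contains only finitely many of its terms. An \emph{adelic line bundle} is a $\QQ$-line bundle with a continuous adelic metric in the sense of \cite{Z95b}, defined over some number field $K$. Heights and arithmetic intersection numbers are divided by $[K:\QQ]$. We may therefore enlarge $K$, and we take it totally imaginary.

An adelic line bundle is \emph{nef} if it is semipositive and its height function is non-negative. Intersection numbers of nef bundles on any subvariety are non-negative. A difference of nef bundles is called \emph{integrable}. The symbol $\boxplus$ denotes the sum of the pull-backs to a product, and other pull-backs are usually left implicit. Degrees in a product of polarized varieties refer to the sum of the polarizations.

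A nef bundle \emph{over} $X$ is a nef bundle on a variety $X'$ with a birational morphism $X'\to X$. It defines a height on a dense open subset of $X$, and we may take $X'$ smooth. For $\QQ$-line bundles on such models, $A\le B$ means that $B-A$ is $\QQ$-linearly equivalent to an effective divisor on a common model. Intersection numbers of nef classes are monotone for this order. If $N$ is big, every height is $O(|h_{\ov N}|+1)$ on a dense open set.

A \emph{function} $f$ on $X$ is a family of continuous real functions on the spaces $X_\sigma(\CC)$, $\sigma:K\to\CC$, invariant under complex conjugation. Integrals are averaged over $\sigma$. For $x\in X(\Qb)$, we write $f(x)$ for the average of $f$ over all complex conjugates of $x$. Multiplying the archimedean metrics of $\ov N$ by $e^{-f}$ gives a bundle $\ov N(f)$ with height $h_{\ov N}+f$ and curvature $c_1(\ov N)+dd^cf$, where $dd^c=\frac{i}{\pi}\partial\ov\partial$.

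We use the following three results.

\begin{itemize}
\item (\emph{Zhang's inequalities} \cite{Z95a,Z95b}): If $\dim V=e$, $\ov N$ is nef and $N$ is big, then
\begin{equation}\label{eq:zhang}
 \frac{\ov N^{e+1}}{(e+1)N^e}\le\zeta(V,\ov N)\le\frac{\ov N^{e+1}}{N^e}.
\end{equation}
The big case follows from the ample case by adding a small nef bundle with ample underlying class. The first inequality holds also when $\ov N$ is only semipositive and $N$ is ample.
\item (\emph{Yuan's criterion} \cite{Y08}, \cite[\S5.2]{YZ}): Let $\ov A,\ov B$ be nef adelic line bundles on a projective or quasi-projective variety of dimension $e$. If $\ov A^{e+1}>(e+1)\ov A^e\ov B$, then $\ov A-\ov B$ is big. In particular $h_{\ov B}\le h_{\ov A}$ on a dense open set.
\item (\emph{Deligne pairing} \cite[Chapter~4]{YZ}): Let $V\to S$ be a surjective morphism of smooth varieties, smooth of relative dimension $k$ over a dense open set $U$, and let $\ov L$ be nef on $V$. There is a nef adelic line bundle $\ov P$ on $U$ such that $h_{\ov P}(x)=\ov L^{k+1}\cdot V_x$ for $x\in U(\Qb)$, and $\ov A^{\dim S}\ov P=\ov A^{\dim S}\ov L^{k+1}$ for every nef $\ov A$ on $S$.
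\end{itemize}

Rigidity of a sequence does not depend on $H$. Since the pull-back of $H$ by a generically finite morphism is big, lifts of rigid sequences along dominant generically finite rational maps are rigid.

Let $\ov D$ be an adelic $\RR$-divisor on a normal variety $X$, with $D$ big. The \emph{condition of Balla\"y--Sombra} \cite[Theorem~2]{BS} asks for semipositive adelic $\RR$-divisors $\ov Q_j$ on models of $X$, with $Q_j$ big and $\ov D-\ov Q_j$ pseudo-effective, such that
\begin{equation}\label{eq:BS}
 \frac{\zeta(X,\ov D)-\inf h_{\ov Q_j}}{\sup\{\lambda\mid Q_j-\lambda D\text{ is big}\}}\longrightarrow0.
\end{equation}
It is verified in \cite{BS} for the canonical heights of semiabelian varieties.

\begin{lemma}\label{lem:BS}
Under this condition, every generic sequence with $h_{\ov D}(x_\nu)\to\zeta(X,\ov D)$ is rigid.
\end{lemma}

\begin{proof}
All heights are bounded along the sequence, so a pseudo-effective divisor has non-negative lower limit along it. Hence the height for the nef divisor $\ov Q_j(-\inf h_{\ov Q_j})$ has upper limit at most the numerator of \eqref{eq:BS}. Adding an arbitrarily small nef adelic $\RR$-divisor makes $Q_j$ rational. It remains to rescale.
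\end{proof}

The next lemma is a variant of the convergence theorem of \cite{BS}. It is used only in \S\ref{sec:group}.

\begin{lemma}\label{lem:limit}
Let $\dim X=e\ge1$, and let $\ov N_t$, $t=1,2,\dots$, be nef bundles over $X$ with $N_t\ge t^2H$. Suppose that some generic sequence satisfies
\begin{equation}\label{eq:small}
 \sup_t\ \limsup_\nu h_{\ov N_t}(x_\nu)<\infty.
\end{equation}
Let $\ov E$ be integrable, and put $m_t=\ov N_t^e\ov E/N_t^e$. There is a constant $C$ such that, for each large $t$,
\[
 |h_{\ov E}-m_t|\le (h_{\ov N_t}+C)/t
\]
on a dense open set. In particular $m_t$ converges, and $h_{\ov E}$ tends to its limit along every generic sequence satisfying \eqref{eq:small}.
\end{lemma}

\begin{proof}
Write $\ov N=\ov N_t$ and $\ov E=\ov E_1-\ov E_2$ with $\ov E_i$ nef. Implied constants are independent of $t$. The nef bundle $\ov Q=\ov N+t^2(\ov E_1+\ov E_2)$ has $Q\le O(1)N$ and essential minimum $O(t^2)$. Thus $\ov Q^{e+1}=O(t^2)N^e$ by \eqref{eq:zhang}. All terms in the expansion of $\ov Q^{e+1}$ are non-negative, so the product of $\ov N^{e+1-i}$ with $i$ factors taken from $\ov E_1,\ov E_2$ is $O(t^{2-2i})N^e$.

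In particular $m_t=O(1)$. By adding the constant $|m_t|$ to one of the $\ov E_i$, we may assume that $m_t=0$, with the same estimates. For $C>0$, put $\ov A=\ov N(C)+t\ov E_1$. Expanding, we find
\[
 \ov A^{e+1}-(e+1)\ov A^e\cdot t\ov E_2\ge\bigl((e+1)C(1-O(1/t))-O(1)\bigr)N^e.
\]
This is positive for a fixed large $C$ and all large $t$. Yuan's criterion gives $h_{\ov N}+C+th_{\ov E}\ge0$ on a dense open set. The same applies to $-\ov E$.
\end{proof}

\section{A uniform variational inequality}\label{sec:var}

The variational principle of Szpiro--Ullmo--Zhang \cite{SUZ}, in the form given by Yuan, has an error term that depends on the metric. We remove this dependence by using plurisubharmonic envelopes, as in Berman--Boucksom \cite{BB}. The comparison of masses on the contact set is an idea from \cite{WN,BGM}.

\begin{proposition}\label{prop:var}
Let $V$ be smooth of dimension $e\ge1$, let $\ov N$ be nef with $N$ big, and put $\mu=c_1(\ov N)^e/N^e$. Let $\omega$ be a smooth semipositive form representing a $\QQ$-line bundle $A\le N$. Let $f$ be a smooth function with $0\le f\le1$ and $-\omega\le dd^cf\le\omega$. Then, for $0\le t\le1/(2e)$,
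\[
 \zeta(V,\ov N(-tf))\ge-t\int f\,d\mu-4et^2.
\]
\end{proposition}

\begin{proof}
Let $\ov H$ be nef with $H$ ample. If $\ov N$ is replaced by $\ov N+\eta\ov H$, the hypotheses persist, and both sides converge to their original values as $\eta\to0^+$. We may thus assume that $N$ is ample.

Put $T=c_1(\ov N)$. Let $u$ be the largest $T$-plurisubharmonic function with $u\le-tf$, and put $T_u=T+dd^cu$. The function $u$ is continuous, and $T_u^e$ is carried by the contact set $\{u=-tf\}$ (see \cite{BB,GZ}). The bundle $\ov N(u)$ is semipositive by \cite{BK}. Integration by parts shows that $\int u\,T^i\wedge T_u^{e-i}$ is non-decreasing in $i$. Since $\ov N^{e+1}\ge0$, we get
\[
 \ov N(u)^{e+1}=\ov N^{e+1}+\sum_{i=0}^e\int u\,T^i\wedge T_u^{e-i}\ge-(e+1)\,t\int f\,T_u^e.
\]
Therefore, by Zhang's inequality,
\begin{equation}\label{eq:env}
 \zeta(V,\ov N(-tf))\ge\zeta(V,\ov N(u))\ge-\frac{t}{N^e}\int f\,T_u^e.
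\end{equation}

Both $u$ and $-tf$ are $(T+t\omega)$-plurisubharmonic. Recall Demailly's inequality \cite[Chapter~3]{GZ}: if $v\le w$ are locally bounded and plurisubharmonic, then $(dd^cv)^e\le(dd^cw)^e$ on $\{v=w\}$. It gives
\[
 T_u^e\le\mathbf 1_{\{u=-tf\}}(T+t\omega+dd^cu)^e\le(T+t\omega-t\,dd^cf)^e\le(T+2t\omega)^e.
\]
The positive measure $(T+2t\omega)^e-T^e$ has mass at most $((1+2t)^e-1)N^e\le4etN^e$. Hence $\int f\,T_u^e\le\int f\,T^e+4etN^e$, and \eqref{eq:env} finishes the proof.
\end{proof}

\section{A height gap for joining families}\label{sec:gap}

The points of a hyperplane are, on average, less orthogonal to each other than independent points of projective space. To make this effect uniform in the measure, we choose the inner product by the following known lemma (see Bourguignon--Li--Yau \cite{BLY}). Forster \cite{F} used the same normalization to bound the sign-rank of a matrix.

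\begin{lemma}\label{lem:balanced}
Let $\mu$ be a probability measure on $\PP^{\ell-1}(\CC)$ that gives no mass to hyperplanes. There is a Hermitian inner product on $\CC^\ell$ for which the orthogonal projections $P_x$ onto the lines $x$ satisfy $\int P_x\,d\mu(x)=I/\ell$.
\end{lemma}

\begin{proof}
Consider $\Phi(Q)=\int\log(Q(x)/|x|^2)\,d\mu$ on positive definite forms of determinant one. Suppose that the largest eigenvalues $\lambda_j$ of forms $Q_j$ tend to infinity. After passing to a subsequence, $Q_j/\lambda_j$ has a non-zero limit. For some $c>0$ and all large $j$, we then have $Q_j(x)\ge c\lambda_j|x|^2$ outside a set of measure at most $1/(2\ell)$. Everywhere we have $Q_j(x)\ge\lambda_j^{1-\ell}|x|^2$. So $\Phi(Q_j)\ge\frac12\log\lambda_j-O(1)$. Thus $\Phi$ has a minimum, and the vanishing of its derivative there is the required identity.
\end{proof}

\begin{theorem}\label{thm:gap}
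Let $W$ be a variety of dimension $n\ge1$ with a very ample line bundle $H$. Let $\ov L$ be a nef bundle over $W$ with $L\ge rH$, $r\in\QQ_{>0}$. Let $\mathcal S$ be a set of subvarieties $Y\subsetneq W$ of degree at most $\delta$, each meeting the open set where $h_{\ov L}$ is defined. If the union of the $Y\times Y$ is Zariski dense in $W\times W$, then
\[
 \sup_{Y\in\mathcal S}\zeta(Y,\ov L)\ge r\,c(n,\delta).
\]
\end{theorem}

\begin{proof}
Compose a finite linear projection $W\to\PP^n$ with the Veronese map of degree $\delta$. This gives $v:W\to\PP^{\ell-1}$ with $v^*\mathcal O(1)=\delta H$ and $\ell$ as in \eqref{eq:c}. No hyperplane contains $v(W)$. Each $v(Y)$ lies in a hyperplane, because the image of $Y$ in $\PP^n$ lies in a hypersurface of degree $\delta$.

Let $W'$ be a smooth model carrying $\ov L$. For each $\sigma$, the measure $\mu_\sigma=c_1(\ov L)_\sigma^n/L^n$ gives no mass to proper subvarieties, since $c_1(\ov L)_\sigma$ has continuous potentials. Choose an inner product for $v_*\mu_\sigma$ by Lemma~\ref{lem:balanced}, with conjugate choices for conjugate embeddings. On $W'\times W'$, put
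\[
 f(x,y)=\tr(P_{v(x)}P_{v(y)})=\frac{|\langle v(x),v(y)\rangle|^2}{|v(x)|^2|v(y)|^2}.
\]
Then $0\le f\le1$ and $\int f\,d(\mu\otimes\mu)=1/\ell$.

We bound $dd^cf$ on $\PP^{\ell-1}\times\PP^{\ell-1}$. For unit vectors $x,y$ and vectors $a\perp x$, $b\perp y$, the value of $\partial_s\partial_{\ov s}f(x+sa,y+sb)$ at $s=0$ is
\[
 |\langle a,y\rangle|^2+|\langle x,b\rangle|^2+2\operatorname{Re}\bigl(\ov{\langle x,y\rangle}\langle a,b\rangle\bigr)-|\langle x,y\rangle|^2(|a|^2+|b|^2).
\]
Its absolute value is at most $2(|a|^2+|b|^2)$, while $\partial_s\partial_{\ov s}\log|x+sa|=|a|^2/2$ at $s=0$. Thus $\pm dd^cf\le4(\omega_1+\omega_2)$, where the $\omega_i$ are the Fubini--Study forms. The pull-back of the right-hand side represents $4\delta(H\boxplus H)$. Proposition~\ref{prop:var} therefore applies to $\ov N=(4\delta/r)(\ov L\boxplus\ov L)$, and gives
\begin{equation}\label{eq:lower}
 \zeta(W'\times W',\ov N(-tf))\ge-t/\ell-8nt^2\qquad(0\le t\le1/(4n)).
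\end{equation}

Suppose that $\zeta(Y,\ov L)<\ep$ for all $Y\in\mathcal S$. Fix a dense open set $O\subset W\times W$ and an integer $q\ge2$, and choose $Y$ with $Y\times Y$ meeting $O$. Since $Y^q$ is irreducible, there are $x_1,\dots,x_q\in Y(\Qb)$ of height less than $\ep$ with $(x_i,x_j)\in O$ for all $i\ne j$.

Under any complex embedding of a common field of definition, the points $v(x_i)$ lie in a hyperplane. The Hermitian matrix $\sum_iP_{v(x_i)}$ then has trace $q$ and rank at most $\ell-1$, so its square has trace at least $q^2/(\ell-1)$. Averaging over the embeddings, we get $\sum_{i,j}f(x_i,x_j)\ge q^2/(\ell-1)$. The diagonal terms add up to $q$, so for some $i\ne j$,
\[
 f(x_i,x_j)\ge\frac1{\ell-1}-\frac1{q-1}.
\]
As $O$ and $q$ are arbitrary,
\begin{equation}\label{eq:upper}
 \zeta(W'\times W',\ov N(-tf))\le 8\delta\ep/r-t/(\ell-1).
\end{equation}
Put $\gamma=1/(\ell(\ell-1))$ and $t=\gamma/(16n)$. By \eqref{eq:lower} and \eqref{eq:upper}, $8\delta\ep/r\ge t\gamma-8nt^2=\gamma^2/(32n)$. This says that $\ep\ge r\,c(n,\delta)$.
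\end{proof}

\begin{corollary}\label{cor:abelian}
Let $A$ be an abelian variety of dimension $g$, and let $\ov L$ be a symmetric very ample line bundle with its canonical metric. If $Y\subset A$ has degree $\delta$ and is not a coset, then $\zeta(Y,\ov L)\ge(2\delta)^{-\kappa}$, where $\kappa$ is effectively computable from $g$.
\end{corollary}

\begin{proof}
Put $Y_0=Y$ and $Y_{j+1}=Y_j-Y_j$. The parallelogram laws for heights and for line bundles give $\zeta(Y_{j+1})\le4\zeta(Y_j)$ and $\deg Y_{j+1}\le8^g(\deg Y_j)^2$. The dimension increases until a coset is reached. So, for some $j<g$, the variety $Y_j$ is not a coset while $B=Y_{j+1}$ is an abelian subvariety.

Choose $y\in Y_j$ of height at most $\zeta(Y_j)+\eta$. The translates of $Y_j-y\subsetneq B$ by the torsion points of $B$ have essential minimum at most $4\zeta(Y_j)+2\eta$, and their squares are dense in $B\times B$. Apply Theorem~\ref{thm:gap} and let $\eta\to0$.
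\end{proof}

\section{Heights of fibers}\label{sec:fib}

For a general correspondence, fiber products take the place of the differences $Y_j-Y_j$. We must show that they remain small. Fibers of height zero play a related role in Xie--Yuan \cite{XY} and in \cite{LLY}.

\begin{proposition}\label{prop:fiber}
Let $S$ and $X$ carry very ample line bundles $H_S$ and $H_X$. Let $V\subset S\times X$ dominate both factors, and have dimension $e$ and degree at most $D$. Let $\ov A$ over $S$ and $\ov L$ over $X$ be nef, with
\[
 H_X\le L\le RH_X,\qquad A\ge DR^eH_S
\]
for a rational number $R\ge1$. Suppose that $\zeta(V,\ov A+\ov L)<\ep$. Then, for all $x$ in a dense open subset of $S$, every component $Y$ of the fiber $V_x$ satisfies
\[
 \zeta(Y,\ov L)\le6^eD\,(h_{\ov A}(x)+\ep).
\]
\end{proposition}

\begin{proof}
Put $s=\dim S$ and $k=e-s$. The case $s=0$ is trivial. Otherwise, choose smooth models $\pi:V'\to S'$ carrying the bundles. Let $\lambda\ge1$ be the degree of $L^k$ on the generic fiber, and put $a_i=A^{s-i}L^{k+i}$, so that $a_0=\lambda A^s$.

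We first show that $a_1\le a_0$. Let $C\subset V'$ be the intersection of the pull-backs of $k+1$ general members of $|H_X|$. Its components meet the locus over which $S'\to S$ is an isomorphism. So $\pi_*C$ is the strict transform of an effective cycle of codimension one on $S$, of degree $H_S^{s-1}H_X^{k+1}\cdot V\le D$. A proper subvariety of $S$ of degree $\delta$ lies in a member of $|\delta H_S|$. Hence
\[
 a_1\le R^{k+1}A^{s-1}\cdot\pi_*C\le R^eD\,A^{s-1}H_S\le A^s\le a_0.
\]
The Khovanskii--Teissier inequalities $a_ia_0^{i-1}\le a_1^i$ now give $a_i\le a_0$ for all $i$, so $(A+L)^e\le2^ea_0$. By \eqref{eq:zhang},
\[
 \ov A^s\ov L^{k+1}\le(\ov A+\ov L)^{e+1}\le(e+1)2^e\ep a_0.
\]

Let $\ov P$ be the Deligne pairing of $\ov L$ for $\pi$. Then $\ov A(\ep)^{s+1}\ge(s+1)\ep A^s$, and
\[
 \ov A(\ep)^s\,\ov P=\ov A^s\ov L^{k+1}+s\ep a_1<6^e\lambda\,\ep A^s.
\]
Yuan's criterion applies to $6^e\lambda\ov A(\ep)$ and $\ov P$. It shows that, on a dense open set,
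\[
 \ov L^{k+1}\cdot V'_x\le6^e\lambda\,(h_{\ov A}(x)+\ep).
\]
The geometric generic fiber has at most $D$ components, and they are conjugate. So each component of a general fiber has $L$-degree at least $\lambda/D$. Each contributes non-negatively to the left-hand side, and \eqref{eq:zhang} gives the result.
\end{proof}

Each use of Proposition~\ref{prop:fiber} requires the bundle on the base to be much larger than the one on the fibers. We organize this as follows. Let $H$ be very ample on $X$, and let $1\le r_j\le R_j$ be rational numbers. A \emph{scale} of type $(r_j,R_j)_{0\le j\le m}$ on $X$ consists of nef bundles $\ov B_0,\dots,\ov B_m$ on a model of $X$, and a dense open set $X^\circ$ over which the model is isomorphic to $X$, such that
\begin{enumerate}
\item the heights $h_j=h_{\ov B_j}$ satisfy $h_0\le\dots\le h_m$ on $X^\circ$, and
\item $r_jH\le B_j\le R_jH$, by means of effective divisors disjoint from $X^\circ$.
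\end{enumerate}
A scale restricts to any subvariety meeting $X^\circ$. Scales of one type on several varieties add up to a scale of that type on their product. We write $\zeta_j$ for the essential minimum of $h_j$. Subvarieties are always assumed to meet the distinguished open set.

It is convenient to work with generic points. Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\Qb$. A \emph{tuple} $a$ is an $\Omega$-point of a variety. We write $\acl(a)$ for the algebraic closure of $\Qb(a)$, and $\dim(a/b)$ for the transcendence degree of $a$ over $\Qb(b)$. The Zariski closure of $a$ over an algebraically closed field $E$ is $\loc(a/E)$, and we omit $E$ when $E=\Qb$. The degree and the essential minima of $a$ are those of $\loc(a)$. They do not increase when coordinates are omitted. Independence means algebraic independence. An \emph{independent copy} of $a$ over $E$ is a generic point of $\loc(a/E)$ independent of $a$ over $E$.

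\begin{corollary}\label{cor:amalgam}
Let $a,b,c$ lie on varieties with scales of the same type, with $b$ and $c$ independent over $\acl(a)$. Suppose that $(a,b)$ and $(a,c)$ have dimension at most $e$ and degree at most $D$, and that $r_j\ge DR_{j-1}^e$. Then $\deg(a,b,c)\le4^eD^2$, and
\[
 \zeta_{j-1}(a,b,c)\le5\cdot6^eD\max\{\zeta_j(a,b),\zeta_j(a,c)\}.
\]
\end{corollary}

\begin{proof}
By independence, $\loc(a,b,c)$ is a component of the fiber product of $\loc(a,b)$ and $\loc(a,c)$ over $\loc(a)$. In the Segre embedding this fiber product is a linear section of $\loc(a,b)\times\loc(a,c)$. B\'ezout's inequality gives the bound on the degree.

Let $\ep$ exceed the maximum in the statement. The points $x\in\loc(a)$ with $h_j(x)<\ep$ are dense. Over a general such point, each component of the fiber of $\loc(a,b,c)$ is a product $Y\times Y'$ of components of the fibers of $\loc(a,b)$ and $\loc(a,c)$. Proposition~\ref{prop:fiber}, with $\ov A=\ov B_j$ and $\ov L=\ov B_{j-1}$, bounds both $\zeta_{j-1}(Y)$ and $\zeta_{j-1}(Y')$ by $2\cdot6^eD\ep$. These fibers are dense in $\loc(a,b,c)$.
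\end{proof}

\section{A criterion for modularity}\label{sec:mod}

We call a pair $(x,z)$ modular if $\loc(x,z)$ is. This means that $x$ and $z$ are independent over $\acl(x)\cap\acl(z)$. Equivalently, the minimal field of definition of $\loc(x/\acl(z))$ lies in $\acl(x)$.

\begin{lemma}\label{lem:double}
Suppose that $(x,z)$ is not modular, and let $x'$ be an independent copy of $x$ over $\acl(z)$.
\begin{enumerate}
\item We have $\dim(x'/x)>\dim(x/z)$.
\item If $(x',x)$ is modular, put $E=\acl(x)\cap\acl(x')$. Then $E\subset\acl(z)$, the tuples $x$ and $x'$ are independent generic points of $\loc(x/E)$, and $\dim(x/E)>\dim(x/z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): We have $\dim(x'/x)\ge\dim(x'/x,z)=\dim(x/z)$. If equality held, then $\loc(x'/\acl(x,z))$ would be defined over $\acl(x)$. This variety is a base change of $\loc(x/\acl(z))$, so $(x,z)$ would be modular.

(2): Independence gives $E\subset\acl(x,z)\cap\acl(x',z)=\acl(z)$. So $x$ and $x'$ have the same locus over $E$. By modularity they are independent over $E$, and $\dim(x/E)=\dim(x'/x)$. Now use (1).
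\end{proof}

\begin{corollary}\label{cor:D}
Let $\dim X=n$, let $\ov L$ be nef with $L$ very ample, and let $\ep<c(n,\delta)$. In the Chow variety, the set of prime divisors $Y$ of degree at most $\delta$ with $\zeta(Y,\ov L)\le\ep$ has closure of dimension at most one.
\end{corollary}

\begin{proof}
Otherwise, let $z$ be a generic point of a component of the closure of dimension at least two. Let $x$ be a generic point of the corresponding prime divisor $Y_z$. Then $\dim(x,z)>n$, so $z\notin\acl(x)$ and $(x,z)$ is not modular. By Lemma~\ref{lem:double}~(1), $(x,x')$ is generic in $X\times X$. So the squares of the given divisors are dense in $X\times X$, contrary to Theorem~\ref{thm:gap}.
\end{proof}

We say that a type of scale is \emph{$(D,\kappa)$-separated} if $r_j\ge(2DR_{j-1})^\kappa$ for all $j\ge1$. The next theorem contains both Theorem~A and the main implication of Theorem~B.

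\begin{theorem}\label{thm:scale}
For every $n$ there is an effectively computable integer $\kappa$ with the following property. Let $m=n+3$, and let $X$ and $Z$ carry scales of the same $(D,\kappa)$-separated type $(r_j,R_j)_{0\le j\le m}$. If $V\subset X\times Z$ has dimension $n$ and degree at most $D$, and is not modular, then
\[
 \zeta_m(V)\ge r_0(2D)^{-\kappa}.
\]
\end{theorem}

\begin{proof}
Fix $\ep>\zeta_m(V)$. We write $\Delta$ for quantities of the form $(2D)^C$, with $C$ effectively computable from $n$. We apply Proposition~\ref{prop:fiber} and Corollary~\ref{cor:amalgam} at most $m$ times in all, to varieties of dimension at most $3n$. All degrees that occur are therefore at most $\Delta$, independently of the scales. The hypotheses of those two results then hold once $\kappa$ is large enough in terms of $n$.

\emph{Step 1: doubling.} Let $(u_0,v_0)$ be a generic point of $V$. Inductively, let $u_{i+1}$ be an independent copy of $u_i$ over $\acl(v_i)$, and put $v_{i+1}=u_i$. The number $\dim(u_i/v_i)$ is at most $n$. By Lemma~\ref{lem:double}~(1) it increases as long as the pair is not modular. So, for some $i<n$, the pair $(u_i,v_i)$ is not modular and $(u_{i+1},v_{i+1})$ is modular.

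Rename $u_i,v_i,u_{i+1}$ as $x,z,x'$, and let $Z$ now denote the ambient variety of $z$. Repeated use of Corollary~\ref{cor:amalgam} gives
\[
 \zeta_3(x,z)\le\Delta\ep,\qquad\zeta_3(x,x')\le\Delta\ep.
\]
Let $E$ be as in Lemma~\ref{lem:double}~(2). Choose a generic point $x_0$ of $\loc(x/E)$, independent of $(x,z)$ over $E$. Then $\loc(x,x_0)=\loc(x,x')$. Since $E\subset\acl(x)$, the tuples $x_0$ and $z$ are independent over $\acl(x)$. Corollary~\ref{cor:amalgam} gives
\begin{equation}\label{eq:triple}
 \zeta_2(x_0,x,z)\le\Delta\ep.
\end{equation}

\emph{Step 2: specialization.} Consider a subvariety $V_1\subset X\times Z$ over an algebraically closed field, with images $W\subset X$ and $Z_1\subset Z$. Over a finite cover $\widetilde Z$ of a dense open subset of $Z_1$, we can choose a component $\mathcal Y$ of $V_1\times_{Z_1}\widetilde Z$ which is flat with geometrically irreducible fibers. We call $V_1$ \emph{joining} if, for some such choice, these fibers have dimension less than $\dim W$ and
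\[
 \mathcal Y\times_{\widetilde Z}\mathcal Y\longrightarrow W\times W
\]
is dominant. Lemma~\ref{lem:double}~(2) says that $\loc(x,z/E)$ is joining.

Since $x_0$ and $x$ have the same locus over $E$, we have $E\subset\acl(x_0)$. Thus $\loc(x,z/\acl(x_0))$ is a base change of $\loc(x,z/E)$, and is joining. It is a component of the geometric generic fiber of $\loc(x_0,x,z)\to\loc(x_0)$.

Spread out this component, together with $W,Z_1,\widetilde Z$ and $\mathcal Y$, over a finite cover of an open subset of $\loc(x_0)$. Geometric irreducibility, dimension and dominance are constructible conditions in families. Hence the fiber over a general algebraic point $s\in\loc(x_0)$ has a joining component $V_1$. By \eqref{eq:triple} we can choose such an $s$ with $h_2(s)\le\Delta\ep$, in the open set given by Proposition~\ref{prop:fiber}. Then $\zeta_1(V_1)\le\Delta\ep$.

\emph{Step 3: the gap.} Apply Proposition~\ref{prop:fiber} to $V_1\to Z_1$. Over a dense set of algebraic points of $Z_1$, all components $Y$ of the fibers satisfy
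\[
 \zeta_0(Y)\le\Delta\ep,\qquad\deg Y\le\Delta.
\]
As $V_1$ is joining, these $Y$ are proper subvarieties of $W$ and their squares are dense in $W\times W$. On $W$ we have $B_0\ge r_0H$. Theorem~\ref{thm:gap} gives $\Delta\ep\ge r_0/\Delta$. We finish by enlarging $\kappa$ and letting $\ep$ decrease to $\zeta_m(V)$.
\end{proof}

\begin{theorem}\label{thm:A}
Let $\ov L$ on $X$ and $\ov M$ on $Z$ be nef, with $L$ and $M$ very ample. If $V\subset X\times Z$ has dimension $n$ and degree $D$ and is not modular, then
\[
 \avol\bigl((\ov L\boxplus\ov M)|_V\bigr)/D\ge\zeta(V,\ov L\boxplus\ov M)\ge(2D)^{-\kappa(n)},
\]
with $\kappa(n)$ effectively computable.
\end{theorem}

\begin{proof}
The first inequality is \eqref{eq:zhang}. Take $\kappa$ and $m$ from Theorem~\ref{thm:scale}, and put $r_0=1$, $r_j=(2Dr_{j-1})^\kappa$ and $R_j=r_j$. The bundles $r_j\ov L$ and $r_j\ov M$ form separated scales. So $r_m\zeta(V,\ov L\boxplus\ov M)\ge(2D)^{-\kappa}$, and $r_m$ is a power of $2D$ whose exponent depends only on $n$.
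\end{proof}

\begin{remark}
The archimedean places are essential. Over a function field, every constant subvariety of a constant variety has height zero, whether it is modular or not.
\end{remark}

\begin{lemma}\label{lem:rigidscale}
Let rigid sequences be given on finitely many varieties. For any $D,\kappa,m$ and $r_0$, these varieties carry scales of a common $(D,\kappa)$-separated type, beginning with $r_0$, such that $\limsup h_m\le m+1$ along each sequence.
\end{lemma}

\begin{proof}
Put $\ov B_{-1}=0$. Once $r_j$ is fixed, choose over each variety a nef $\ov N_j$ with $N_j\ge r_jH$ and $\limsup h_{\ov N_j}\le1$, and put $\ov B_j=\ov B_{j-1}+\ov N_j$. Then choose $R_j$, and after it $r_{j+1}$, large enough. At the end, shrink the open sets so that they avoid the finitely many divisors involved.
\end{proof}

\begin{theorem}\label{thm:B}
A subvariety $V\subset X\times Z$ dominating both factors is modular if and only if some cover of $V$ carries a generic sequence with rigid projections. If $\ov D$ and $\ov E$ satisfy \eqref{eq:BS} and $V$ is not modular, then $\zeta(V,\ov D\boxplus\ov E)>\zeta(X,\ov D)+\zeta(Z,\ov E)$.
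\end{theorem}

\begin{proof}
Modularity is unchanged on passing to a cover. Suppose that $V$ is not modular and carries such a sequence. Lemma~\ref{lem:rigidscale} and Theorem~\ref{thm:scale} give $r_0(2D)^{-\kappa}\le2(m+1)$ for every $r_0$, which is absurd.

Conversely, let $(x,z)$ be modular, and put $E=\acl(x)\cap\acl(z)$. Choose a transcendence basis $b$ of $E$. Complete it to transcendence bases $(b,u)$ of $\acl(x)$ and $(b,w)$ of $\acl(z)$. Then $(b,u,w)$ is a transcendence basis of $\acl(x,z)$. The locus of $((x,b,u),(z,b,w))$ is a cover of $V$, and it has a generic sequence on which all coordinates of $b,u,w$ are roots of unity. Multiples of the Weil heights of $(b,u)$ and $(b,w)$ show that both projections are rigid.

In the last assertion, the weak inequality is clear. If equality held, a generic sequence realizing it would have small projections, and these are rigid by Lemma~\ref{lem:BS}.
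\end{proof}

\section{A characterization of semiabelian varieties}\label{sec:group}

We use Hrushovski's group configuration theorem in the following form (see \cite[Chapter~5]{P} and \cite[\S3]{BBr}).

\begin{theorem}\label{thm:config}
Place six tuples of dimension $d$ at the six intersection points of four lines in general position. Suppose that each of three tuples on a line is algebraic over the other two, and that any three tuples not on a line are independent. If $x_1,x_2,x_3$ are on a line, there are a connected algebraic group $G$ of dimension $d$ and generic points $g_1,g_2,g_3$ of $G$ with $g_1g_2g_3=1$ and $\acl(g_i)=\acl(x_i)$.
\end{theorem}

The theorem is usually stated after an independent extension of the base field. Specializing the group and the correspondences gives the statement over $\Qb$.

Let $V\subset X_1\times X_2\times X_3$ be as in Theorem~C, with generic point $(x_1,x_2,x_3)$. Let $(y_1,y_2)$ be an independent copy of $(x_1,x_2)$ over $\acl(x_3)$. We consider the two pairs
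\begin{equation}\label{eq:pairs}
 \bigl((x_1,y_1),(x_2,y_2)\bigr),\qquad\bigl((x_2,y_1),(x_1,y_2)\bigr).
\end{equation}

\begin{lemma}\label{lem:comm}
If both pairs \eqref{eq:pairs} are modular, there are a connected commutative group $G$ of dimension $d$ and generic points $g_i$ of $G$ with $\acl(g_i)=\acl(x_i)$ and $g_1+g_2+g_3=0$.
\end{lemma}

\begin{proof}
The tuple $(x_1,x_2,y_1,y_2)$ has dimension $3d$ and is algebraic over any three of its members, which are therefore independent. By modularity, $\acl(x_1,y_1)\cap\acl(x_2,y_2)=\acl(w)$ for a tuple $w$ of dimension $d$. Since $x_1$ is independent of $(x_2,y_2)$, it is independent of $w$. By dimension, $\acl(x_1,w)=\acl(x_1,y_1)$, and likewise for $y_1,x_2,y_2$. Take as lines
\[
 \{x_1,x_2,x_3\},\quad\{y_1,y_2,x_3\},\quad\{x_1,y_1,w\},\quad\{x_2,y_2,w\}.
\]
All six tuples are algebraic over any three that are not on a line, so any such three are independent. Theorem~\ref{thm:config} provides $G$ and the $g_i$.

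Let $g_1',g_2'$ be the copies of $g_1,g_2$ corresponding to $y_1,y_2$, so that $g_1g_2=g_1'g_2'$. The locus of $(g_2,g_1')$ over $\acl(g_1,g_2')$ is the graph of $g\mapsto g_1g(g_2')^{-1}$. Its field of definition has transcendence degree $2d-\dim Z(G)$, where $Z(G)$ is the center. By modularity of the second pair, this is at most $d$. Hence $G$ is commutative.
\end{proof}

\begin{theorem}\label{thm:C}
Some cover of $V$ carries a generic sequence with three rigid projections if and only if there are a semiabelian variety $G$ of dimension $d$, a cover $V'\subset\prod X_i'$, and dominant rational maps $g_i:X_i'\dashrightarrow G$ with $g_1+g_2+g_3=0$ on $V'$.
\end{theorem}

\begin{proof}
If $G$ exists, lift to $V'$ a generic sequence of torsion points of $\{g_1+g_2+g_3=0\}$. Its projections are rigid by Lemma~\ref{lem:BS}.

Conversely, we may assume that $V$ itself carries a generic sequence $(x_{1,\nu},x_{2,\nu},x_{3,\nu})$ with rigid projections. Put $m=3d+3$. Use Lemma~\ref{lem:rigidscale} to choose sufficiently separated scales with indices $0,\dots,m+1$. By Corollary~\ref{cor:amalgam}, $\zeta_m(x_1,x_2,y_1,y_2)$ is bounded independently of $r_0$. By Theorem~\ref{thm:scale}, both pairs \eqref{eq:pairs} are modular. Take $G$ and the $g_i$ from Lemma~\ref{lem:comm}.

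Replace $X_i$ by a smooth model of $\loc(x_i,g_i)$, replace $V$ by the corresponding cover, and lift the sequence. The $g_i$ are now rational maps $X_i\dashrightarrow G$. Write
\[
 0\to T\times U\to G\to A\to0,
\]
with $T$ a torus, $U$ a vector group and $A$ an abelian variety. Let $a_i:X_i\to A$ be the induced morphisms. We must show that $U=0$. Choose nef bundles $\ov N_{i,t}$ over $X_i$ with $N_{i,t}\ge t^2H$ and $\limsup_\nu h_{\ov N_{i,t}}(x_{i,\nu})\le1$. We apply Lemma~\ref{lem:limit} to these and to the sums $\ov N_{i,t}\boxplus\ov N_{j,t}$. Let $K$ be a field of definition of all the varieties and maps, and fix $\sigma:K\to\CC$.

\emph{Step 1: the limit measures.} Apply Lemma~\ref{lem:limit} to the trivial bundle twisted by a smooth function. It shows that the Galois orbits of $x_{i,\nu}$ converge to a measure $\mu_i$ on $X_{i,\sigma}(\CC)$. Likewise, the orbits of all generic sequences in $X_i\times X_j$ satisfying \eqref{eq:small} have one and the same limit.

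This limit is $\mu_i\otimes\mu_j$. To see this, consider a test function $f\otimes f'$. In the notation of Lemma~\ref{lem:limit}, $m_t$ is the average of the products of the integrals of $f$ and $f'$, taken over the embeddings of a field of definition of the $\ov N_{i,t}$. If these bundles are defined over $K$, the assertion follows. We can arrange that they are, by replacing the sequence as follows. Let $\ov N'_{i,t}$ be the average of the conjugates of $\ov N_{i,t}$ over $K$. Since the fields of definition may grow with $t$, the two bundles need not have the same height. We therefore avoid this replacement and keep track of the embedding.

Precisely, let $\Sigma$ be the profinite set of embeddings $\tau:\Qb\to\CC$ extending $\sigma$, with its uniform measure. Attach to an algebraic point $x$ the law of $(\tau,\tau x)$ on $\Sigma\times X_{\sigma}(\CC)$. Smooth functions defined over finite extensions of $K$ are dense among the continuous functions on this space. So Lemma~\ref{lem:limit} gives a limit law for $x_{i,\nu}$, with disintegration $(\mu_{i,\tau})_{\tau\in\Sigma}$ and average $\mu_i$. It also gives a common limit law for the sequences in $X_i\times X_j$ described above.

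Among those sequences are $(x_{i,\nu},x_{j,\nu'})$, for any $\nu'=\nu'(\nu)$ that grows fast enough. For fixed $\nu$, the point $\tau x_{i,\nu}$ is a locally constant function of $\tau$. Letting first $\nu'$ and then $\nu$ tend to infinity, we see that the common limit law has disintegration $\mu_{i,\tau}\otimes\mu_{j,\tau}$. This fiberwise product formula is the only one that we use. It applies to $(x_{i,\nu},x_{j,\nu})$ for $i\ne j$.

The measure $\mu_i$ gives no mass to a divisor defined over $K$. Indeed, bounded height bounds the averages of $-\log\|s\|_\sigma$ for a section $s$ defining it. Take a limit law of the sequence on $\Sigma\times V_\sigma(\CC)$. For almost every $\tau$, it makes $g_1,g_2,g_3$ pairwise independent random points of $G_\sigma(\CC)$ with sum zero.

Let $\rho:G_\sigma(\CC)\to\RR^q$ be the quotient by the maximal compact subgroup, and let $\varphi_i$ be the characteristic function of $\rho(g_i)$. Then $|\varphi_3|=|\varphi_1||\varphi_2|$, and the same holds after permuting the indices. Near the origin the $\varphi_i$ do not vanish, so $|\varphi_i|=1$ there. Hence $\rho\circ g_1$ is $\mu_{1,\tau}$-almost everywhere constant, for almost every $\tau$.

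\emph{Step 2: the abelian part.} Let $\ov\Theta$ be a symmetric very ample bundle on $A$ with its canonical metric, and let $\langle\ ,\ \rangle$ and $|\cdot|$ be the N\'eron--Tate pairing and norm. The function $\langle a_i(x),a_j(y)\rangle$ is the height for an integrable bundle. So it has a common limit $c_{ij}$ along the sequences of Step~1.

Apply the relation $a_1+a_2+a_3=0$ at the index $\nu'$, and then at the index $\nu$. This gives
\[
 c_{11}+c_{12}+c_{13}=0,\qquad|a_1(x_{1,\nu})|^2\to-c_{12}-c_{13}=c_{11}.
\]
Therefore $|a_1(x_{1,\nu})-a_1(x_{1,\nu'})|\to0$ whenever $\nu'$ grows fast enough. Consequently, for every $\eta>0$ there is $b\in A(\Qb)$ with
\begin{equation}\label{eq:b}
 \limsup_\nu|a_1(x_{1,\nu})-b|^2<\eta.
\end{equation}

\emph{Step 3: the vector part.} Fix a nef metric $\ov H$ on the polarization of $X_1$. Apply Proposition~\ref{prop:fiber} to the graph of $a_1$ in $A\times X_1$, with $\ov L=\ov N_{1,t}+\ov H$. On the base, take $r$ times the translate of $\ov\Theta$ with height $|\cdot-b|^2$. Here we first choose $r$ large in terms of $t$, and then choose $b$ by \eqref{eq:b} with $\eta=1/r$. The degree of the graph does not depend on $b$. The torsion translates of $b$ are dense and have height zero. So, over a dense subset of $A$, the components $Y$ of the fibers of $a_1$ satisfy $\zeta(Y,\ov N_{1,t}+\ov H)<C$, with $C$ independent of $t$.

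Let $W$ be the locus of $(x_1,x_1')$, where $x_1'$ is an independent copy of $x_1$ over $\acl(a_1(x_1))$. It is defined over $K$. For each $t$ the squares $Y\times Y$ are dense in $W$. Choose a generic sequence $(w_t,w_t')$ in $W$ whose coordinates have $(\ov N_{1,t}+\ov H)$-height less than $C$. We can require them to lie in the open sets given by Lemma~\ref{lem:limit} for the first $t$ members of a countable dense set of test functions. Then the laws of $w_t$ and of $w_t'$ both converge to the law with disintegration $(\mu_{1,\tau})$.

Suppose that $U\ne0$. On $W$, the difference $g_1(w)-g_1(w')$ is a dominant rational map to $T\times U$. Composing it with a non-zero linear form on $U$ gives a non-zero rational function $\psi$ on $W$. For any limit law of $(w_t,w_t')$, Step~1 shows that this difference lies almost surely in a compact subgroup of $T\times U$. So $\psi=0$ almost surely. The conjugates over $\sigma$ of the non-zero algebraic numbers $\psi(w_t,w_t')$ thus tend to zero in measure, and the heights of these numbers tend to infinity. This is impossible, because $(w_t,w_t')$ is a generic sequence of bounded height. Hence $U=0$.
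\end{proof}

\begin{remark}
The commutative part of the conclusion is uniform. Let the $X_i$ carry nef metrics on very ample line bundles, and let $V$ have degree $D$. Use the scales from the proof of Theorem~\ref{thm:A} in place of those from Lemma~\ref{lem:rigidscale}. We find that the conclusion of Lemma~\ref{lem:comm} holds as soon as $\zeta(V)<(2D)^{-\kappa}$, where $\kappa$ depends only on $d$.
\end{remark}

\appendix
\section*{Correction to Step 1 of the proof of Theorem~\ref{thm:C}}
The second paragraph of that step, beginning ``This limit is $\mu_i\otimes\mu_j$'', should be omitted. Its assertion is justified only when the bundles $\ov N_{i,t}$ are defined over $K$, and it is not used. The proof uses only the fiberwise formula $\mu_{i,\tau}\otimes\mu_{j,\tau}$, which is proved in general in the two paragraphs that follow it.

\end{document}
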